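# The Average Size of $n$-Selmer Groups of Elliptic Curves over Function Fields of Any Genus and Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a global function field of arbitrary genus and arbitrary characteristic $p$, with constant field $\mathbb F_q$. Let $n$ be prime to $p$. We prove that the $n$-Selmer groups of all elliptic curves over $K$, ordered by height, have average size $\sum_{m\mid n}m$ once $q$ exceeds a bound depending only on $n$. Each higher moment also takes its predicted value for large $q$. As a result, the average rank is at most $\frac12+O(\log\log q/\log q)$, with an absolute implied constant. Characteristics $2$ and $3$ are included. The proof works directly in characteristic $p$, by degenerating the base curve and letting the new components move.

## 1. Introduction

Half of the elliptic curves over a global field are expected to have rank $0$, and the other half rank $1$. The best upper bounds for the average rank come from Selmer groups. Together with equidistribution of root numbers, the following conjecture would give the optimal bound (see [dJ], [PR], [BS], [BKLPR]).

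**Conjecture A.** *Over any global field, the $n$-Selmer groups of elliptic curves ordered by height have average size $\sum_{m\mid n}m$.*

Achenjang [Ach] proved an upper bound for $n=2$ over every global function field, with no restriction on genus or characteristic. In the same generality, we prove the conjecture for every $n$ prime to the characteristic, provided that the constant field is large.

**Setup 1.1.** Let $B$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbb F_q$. Let $p$ be the characteristic and $K=\mathbb F_q(B)$. The height of $E/K$ is the degree of its Hodge bundle. We write $\operatorname{Avg}_d$ for the average over curves of height $d$, each weighted by $1/\#\operatorname{Aut}(E)$. Let $\nu=\nu(n,r)$ be the number of maximal isotropic subgroups of the symplectic module $(\mathbb Z/n)^{2r}$. Thus
$$\nu(n,1)=\sum_{m\mid n}m,\qquad \nu(\ell,r)=\prod_{i=1}^r(\ell^i+1)\quad\text{for $\ell$ prime.}$$
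The numbers $\nu(n,r)$ are the moments predicted in [PR] and [BKLPR].

**Theorem B.** *There is an absolute constant $C$ with the following property. If $p\nmid n$ and $q\ge(2n)^{Cr^3\nu(n,r)}$, then*
$$\operatorname{Avg}_d\,\#\operatorname{Sel}_n(E)^r=\nu(n,r)+O_{K,n,r}(2^{-d}).$$
*In particular, Conjecture A holds for $K$ and $n$ if $p\nmid n$ and $q\ge(2n)^{C\nu(n,1)}$.*

The bound on $q$ involves neither $g$ nor $p$. The next two statements are therefore uniform over all function fields.

**Corollary C.** *Suppose $q$ exceeds an absolute constant, and put $\kappa=C\log\log q/\log q$. Then*
$$\limsup_{d\to\infty}\operatorname{Avg}_d\operatorname{rank}E(K)\le\tfrac12+\kappa .$$
*Curves of rank at least $2$ have upper density at most $\kappa$. Curves which have rank $0$ and satisfy the Birch and Swinnerton-Dyer conjecture have lower density at least $\frac12-\kappa$.*

**Corollary D.** *Fix a prime $\ell$ and $s\ge0$. Let $K$ run through any sequence of function fields with $p\ne\ell$ and $q\to\infty$. The upper and lower densities of curves with $\dim\operatorname{Sel}_\ell(E)=s$ both tend to the Poonen–Rains value*
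$$\prod_{i\ge0}(1+\ell^{-i})^{-1}\prod_{i=1}^s\frac{\ell}{\ell^i-1}.$$

Both corollaries use the following by-product of the method.

**Theorem E.** *If $q$ exceeds an absolute constant, the root number $\varepsilon(E)$ satisfies $\operatorname{Avg}_d\varepsilon(E)=O_K(2^{-d})$.*

**Remark 1.2.** We do not treat $p\mid n$ or small $q$. In particular, Theorem B does not contain Achenjang's bound for $2$-Selmer groups in characteristic $2$. Nor do we obtain average rank exactly $\frac12$ over any single field.

**Prior Work.** De Jong [dJ] bounded the average for $n=3$ over $\mathbb F_q(t)$, and Hồ, Lê Hùng and Ngô [HLN] bounded it for $n=2$ and $p\ge5$. Bhargava and Shankar [BS] proved Conjecture A over $\mathbb Q$ for $n\le5$. Bhargava, Shankar and Wang [BSW] extended these cases to global fields of characteristic prime to $6n$, obtaining average rank at most $1.05$ when $p\ge7$. For a general $K$ of characteristic $2$, the rank bound of [Ach] is $\frac32+O_g(1/q)$. All of these works parameterize Selmer elements explicitly.

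For general $n$, Landesman [Lan] and Feng, Landesman and Rains [FLR] treated $\mathbb F_q(t)$ with the height fixed and $q\to\infty$. With the height tending to infinity first, Ellenberg and Landesman [EL] and Landesman and Levy [LL] computed Selmer moments in quadratic twist families, assuming odd characteristic and tame ramification. Their results are the closest to ours. Like them, we follow the strategy of Ellenberg, Venkatesh and Westerland [EVW]: control cohomology in a range linear in the height, and bound the remaining Betti numbers exponentially.

**New Ideas in Small Characteristics.** The papers [EVW], [EL] and [LL] compute over $\mathbb C$ and specialize, using tameness. Our covers are wildly ramified when $p=2$, so we argue in characteristic $p$.

1. We let $B$ acquire rational components, called *bubbles*. A Lefschetz theorem shows that cohomology classes of low degree are detected on these degenerations.
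2. Functions on the geometric Selmer group form a representation of a finite Heisenberg group. Each maximal isotropic subgroup of $(\mathbb Z/n)^{2r}$ gives an invariant vector. This explains the main term.
3. Moving a bubble along $B$ acts through the Heisenberg group. Modulo the main term, a suitable moving bubble has no invariants, so many of them together kill all cohomology of low degree.

**Paper Organization.** Section 2 fixes conventions. Section 3 constructs the degenerations, and Section 4 studies the Heisenberg action. Section 5 proves the Lefschetz theorem, and Section 6 deduces the vanishing theorem. Section 7 proves the results above. Two appendices treat covers of products and Betti numbers.

## 2. Conventions

**Constants.** The letter $C$ denotes a large absolute constant, which may increase from one occurrence to the next.

**Sheaves.** Outside Section 7 we work over $\overline{\mathbb F}_q$ and suppress Tate twists. Coefficients are $\mathbb Z/n$, or $\overline{\mathbb Q}_{\ell'}\cong\mathbb C$ for an auxiliary prime $\ell'\ne p$. Our complex local systems have finite monodromy, so they are semisimple.

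A local system on a smooth variety of dimension $a$ lies in ${}^pD^{\ge a}$. For $F\in{}^pD^{\ge a}$ we use the following facts from [BBD, §4].

- A direct image $Rf_*F$ along a map with fibers of dimension at most $b$ lies in ${}^pD^{\ge a-b}$.
- The restriction of $F$ to the zero locus of $b$ functions lies in ${}^pD^{\ge a-b}$. If the ambient variety is affine, then $H^j_c(F)=0$ on the complement of this locus for $j\le a-b$.
- Cohomology of $F$ with supports in $Z$ vanishes in degrees below $a-\dim Z$.

**The fiber principle.** Let $X\to Z$ be a smooth map to a smooth connected variety, and let $F$ be a local system on $X$. Suppose $H^{<j}(F)$ vanishes on every fiber. Then it vanishes on $X$, and $H^j(X,F)$ injects into $H^j$ of a general fiber. This follows from Poincaré duality and the Leray sequence with compact supports.

Passing to a torsor under a torus changes neither the first nonzero cohomology group nor its degree. So when applying the principle we may choose trivializations of lines.

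**Specialization.** Let $F$ be a local system on a smooth variety, and let $\sigma$ be a function with smooth zero divisor. With $\{\sigma\}$ the Kummer class, define
$$\operatorname{sp}_\sigma:H^j(\{\sigma\neq0\},F)\to H^j(\{\sigma=0\},F),\qquad\alpha\mapsto\operatorname{Res}(\alpha\cup\{\sigma\}).$$
This commutes with maps of local systems and with pullbacks preserving $\sigma$. If $\sigma\tau=0$ has normal crossings, then $\operatorname{sp}_\sigma$ and $\operatorname{sp}_\tau$ commute up to sign.

**Weierstrass equations.** For a line bundle $\mathscr L$, put $W(\mathscr L)=\bigoplus_{i\in\{1,2,3,4,6\}}H^0(B,\mathscr L^i)$. An equation $w=(a_i)$ has a discriminant $\Delta(w)$ and defines a Weierstrass fibration $f$. We write $G=R^1f_*\mathbb Z/n$. This sheaf is $E[n]$ where $\Delta\ne0$. Its stalk at a simple zero of $\Delta$ is the group of inertia invariants.

**Lattices.** Let $U$ be the hyperbolic plane, and put $\mathrm{II}_c=U^{2c-2}\oplus E_8(-1)^c$. We write $O^+$ for the isometries of real spinor norm one, normalized to contain the reflections in $(-2)$-vectors. Its determinant-one subgroup is $SO^+$.

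## 3. Weierstrass Equations and Their Degenerations

### 3.1. Preliminaries

Let $\Sigma_e\subset W(\mathscr L)$ be the closed set of $w$ for which $\Delta(w)$ vanishes on $2Z$ for some effective divisor $Z$ of degree $e$. If $w\notin\Sigma_e$, then $\Delta(w)\ne0$ and its multiple zeros have total multiplicity at most $3e$.

**Lemma 3.1.** *If $2e\le\deg\mathscr L-2g$, then $\Sigma_e$ has codimension at least $e/4$.*

*Proof.* Write $Z=\sum z_vv$. The jets of $w$ on $2Z$ can be prescribed freely. Since $\Delta=0$ is a reduced hypersurface in $\mathbb A^5$, the condition $v(\Delta)\ge2$ has codimension at least $2$.

Up to a unit, $\Delta$ is monic of degree $4$ in $a_3$ if $p\ne3$, and monic of degree $3$ in $a_4$ if $p\ne2$. Given the other coefficients, the condition $v(\Delta)\ge2z_v$ thus leaves finitely many choices for this one modulo $\mathfrak m_v^{\lceil z_v/2\rceil}$. Allowing $v$ to move, each point of $Z$ costs at least $\max(2,z_v/2)-1\ge z_v/4$ dimensions. ∎

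The next lemma is a form of Tougeron's finite determinacy argument.

**Lemma 3.2.** *Let $A$ be a ring which is henselian along $t\in A$. Let $w,w'\in A^5$ be congruent modulo $t\Delta(w)^2$. Then the two affine Weierstrass curves have isomorphic henselizations along $t=0$, by an $A$-isomorphism which is the identity modulo $t$.*

*Proof.* Let $F,F'$ be the equations, so $F'-F=\Delta^2h$ with $t\mid h$. The universal locus $F=F_x=F_y=0$ is an affine space over $\mathbb Z$ on which $\Delta$ vanishes. Hence $\Delta=u_0F+u_1F_x+u_2F_y$ for some polynomials $u_i$. Taylor expansion gives
$$(1+z\Delta u_0)\,F(x+z\Delta u_1,\;y+z\Delta u_2)=F+\Delta^2\bigl(z+z^2P(z)\bigr).$$
By Hensel's lemma, $z+z^2P(z)=h$ has a solution divisible by $t$. ∎

**Lemma 3.3.** *Let $w$ be minimal of positive height. Suppose that more than half of the zeros of $\Delta(w)$, counted with multiplicity, are simple.*

1. *The geometric monodromy group of $E[n]$ is $\operatorname{SL}_2(\mathbb Z/n)$.*
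2. *Let $x$ be a nontrivial $E[n]$-torsor over the function field which is locally trivial at the simple zeros. On the cover trivializing $E[n]$, it becomes a homomorphism with image $E[n']$ for some $n'>1$.*

*Proof.* Suppose $E$ has an isogeny of prime degree $\ell\ne p$. Such an isogeny preserves the Hodge bundle, and it turns each $I_1$ fiber into an $I_\ell$ fiber. Comparing degrees of discriminants gives a contradiction. So $E[\ell]$ is irreducible.

Inertia at a simple zero acts by a transvection which is nontrivial modulo each $\ell\mid n$. By irreducibility, two conjugates have independent axes modulo $\ell$. Their $\ell$-primary parts generate the $\ell$-factor of $\operatorname{SL}_2(\mathbb Z/n)$. This proves (1).

The image in (2) is stable under $\operatorname{SL}_2(\mathbb Z/n)$, so it is some $E[n']$. If $n'=1$, the affine action on the fiber of $x$ factors through $\operatorname{SL}_2(\mathbb Z/n)$. Choose two conjugate inertia generators whose axes form a basis. Each fixes a coset of its axis, and these cosets meet. The two elements generate the group, so $x$ is trivial. ∎

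### 3.2. Bubbles

**Setup 3.4.** A *type* is a nonzero effective divisor $D$ together with $\xi\in\mathscr O_D^5$, such that at each $v\in D$ the equation $\xi$ is minimal and $D$ has multiplicity $2v(\Delta(\xi))+1$. Fix a type and a height $d$. Let $X_0$ be the smooth variety of triples $(\mathscr L,\varphi,w)$ where

- $\mathscr L$ has degree $d$, and $\varphi$ trivializes $\mathscr L|_D$;
- $w\in W(\mathscr L)$ satisfies $\varphi(w|_D)=\xi$;
- $\Delta(w)$ has only simple zeros outside $D$.

By Lemma 3.2, the singularities of the Weierstrass surfaces are locally constant along $X_0$. Their minimal resolutions $S$ therefore form a smooth proper family.

Let $\Lambda\subset H^2(S,\mu_n)$ be the orthogonal complement of the fiber and the zero section. By Lemma 3.3 it is the reduction of a unimodular $n$-adic lattice. This lattice is even, because the canonical class is a multiple of the fiber. So $\Lambda$ is a local system of free $\mathbb Z/n$-modules with a nondegenerate quadratic form $Q$. Let $R\subset\Lambda$ be spanned by the fiber components missing the zero section. It is constant along $X_0$.

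**Construction 3.5.** Choose distinct points $t_1,\dots,t_s\in B\setminus D$ and integers $c_k\ge3$. We always assume
$$d\ge C\Bigl(g+\deg D+\sum c_k\Bigr).\tag{3.1}$$
Blow up $B\times\mathbb A^s$ along the subschemes $\{t=t_k,\ \sigma_k^n=0\}$, and twist $\mathscr L$ by $-c_k$ times the $k$-th exceptional divisor. Consider Weierstrass equations on the fibers over $\mathbb A^s$.

Concretely, expand $a_i=\sum a_{i\mu}z^\mu$ in a coordinate at $t_k$. We are introducing new variables by
$$a_{i\mu}=\sigma_k^{\,n(ic_k-\mu)}\,b_{i\mu}\qquad(0\le\mu\le ic_k).\tag{3.2}$$
Where $\sigma_k\ne0$, nothing changes. Where $\sigma_k=0$, the equation on $B$ becomes one for $\mathscr L(-c_kt_k)$. The curve also acquires a component $P_k\cong\mathbb P^1$, attached at $\infty$, which carries the equation $b_i=\sum b_{i\mu}z^\mu$. We call this a *bubble of height $c_k$*.

An equation is *good* if it restricts to $\xi$ on $D$, and $\Delta$ is nonzero at the nodes and has only simple zeros outside $D$. Good equations form a smooth variety, in which $\mathscr L$, $\varphi$ and the $t_k$ may vary. Its open part $\prod\sigma_k\ne0$ maps to $X_0$. A double zero at a given point has codimension $2$, so good equations exist with any prescribed smooth cubics at the nodes.

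**Lemma 3.6.** *The local system $\Lambda$ extends over the variety of good equations. At a point with bubbles $P_1,\dots,P_s$, put $B'=B\setminus(D\cup\{t_k\})$.*

1. *The groups $R$ and $L_k=H^1_c(P_k\setminus\infty,G)$ are mutually orthogonal, and $R\oplus\bigoplus L_k$ is a direct summand of $\Lambda$. The radical of $L_k$ is $N_k=G_{t_k}$. The form $Q$ vanishes on $N_k$, and $L_k/N_k\cong\mathrm{II}_{c_k}/n$.*
2. *Put $M=(R\oplus\bigoplus L_k)^\perp$. Then $M/\bigoplus N_k=H^1(B,G)$, and $M^\perp$ is the kernel of restriction $\Lambda\to H^1(B',G)$.*
3. *Let $J$ be a set of bubbles, and let $\Lambda^-$ belong to the equation obtained by deleting them. Then $(\bigoplus_{k\in J}L_k)^\perp$ consists of an element $x\in\Lambda^-$ together with, for each $k\in J$, a point over $t_k$ of the $G$-torsor defined by $x$. This description holds in families.*

*Proof.* The zero section splits two constant summands off $R(S\to B)_*\mu_n[1]$. Let $\mathscr K$ be the remaining summand. Then $\Lambda=H^1(B,\mathscr K)$ and $\mathscr H^0\mathscr K=G$, while $\mathscr H^1\mathscr K$ is the skyscraper sheaf on $D$ dual to the exceptional components.

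Near a node, $\mathscr K=G$ is lisse. The nearby value of $\Lambda$ is $H^1$ of $R\Psi\mathscr K$ on the nodal curve. This complex differs from $\mathscr K$ only at the nodes, where it is the cohomology of an annulus. For the smoothing $uv=\sigma$, inertia acts tamely by an operator $\gamma$ with $(\gamma-1)^2=0$. Our smoothing is $uv=\sigma^n$, and $\gamma^n=1$. So $\Lambda$ extends, by purity.

By Lemma 3.3, $H^0(G)$ and $H^2_c(G)$ vanish on every nonempty open subset of every component, also modulo each prime. Hence all the groups $H^1$ and $H^1_c$ are free. Moreover, $H^1_c$ of the complement of a union of components injects into $\Lambda$, with quotient $H^1$ of that union.

Apply this to the open sets $P_k\setminus\infty$, $B\setminus\{t_k\}$, and the complement of $\bigcup_JP_k$. Poincaré duality then gives (1)–(3). In particular, $M$ is the image of $H^1_c(B',G)$. The isometry type of $L_k/N_k=H^1(P_k,G)$ is found by lifting the bubble to characteristic zero. Finally, (3) holds in families where the other $\sigma_k$ are nonzero. It extends to the whole locus $\sigma_J=0$ because both sides are lisse. ∎

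### 3.3. The Monodromy of a Bubble

Fix a smooth Weierstrass cubic $\epsilon$. Let $\mathfrak B$ be the variety of good bubbles of height $c\ge4$ with value $\epsilon$ at $\infty$. Moving one bubble in $\mathfrak B$, with everything else fixed, gives a group $\Gamma\subset O(\Lambda)$. If $L$ is the lattice of this bubble, then $\Gamma$ acts trivially on $L^\perp$ by Lemma 3.6(3).

We use Ebeling's theorem [Eb]. The monodromy group of a non-hyperbolic isolated surface singularity in $\mathbb C^3$ consists of all isometries of the Milnor lattice $L_{\mathbb Z}$ which have real spinor norm one and act trivially on $\operatorname{coker}(L_{\mathbb Z}\to L_{\mathbb Z}^\vee)$. Big monodromy over $\mathbb C$ is also the key input of [Lan].

**Proposition 3.7.** *Let $L'$ be any complement to the radical $N$ in $L$. There is an isometry $L'\cong\mathrm{II}_c/n$ under which $\Gamma$ contains the image of $SO^+(\mathrm{II}_c)$, acting trivially on $L'^\perp$. Also, $\Gamma$ contains an element of determinant $-1$.*

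*Proof.* Lift $\epsilon$ to the Witt ring $\mathcal O$. Let $Z=\operatorname{Spec}\mathcal O[[b_{i\mu}:\mu<ic]]$. The sheaf $L$ is lisse where the surface defined by $b$ is smooth. Let $Z'$ be the normalization of $Z$ in the Galois cover trivializing $L$.

Over $\mathbb C$, the variables $b_{i\mu}$ deform the quasi-homogeneous isolated singularity $a_i=\epsilon_iz^{ic}$. They do so by monomials of lower weight, including $1,x,y,z$. Thus $L$ is the reduction of the Milnor lattice $\mathrm{II}_c\oplus\mathbb Z^2$, and $\operatorname{Gal}(Z'/Z)$ contains the image of the monodromy group of the singularity.

We claim that the special fiber of $Z'$ is irreducible, so that this whole Galois group occurs in characteristic $p$. The special fiber is connected in codimension one [SGA2, XIII, 2.1]. It therefore suffices to see that it has only one branch at each point of codimension one. This is clear where the cover is étale.

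At the other points, a count of jets shows that $\Delta$ has one double zero, at a nodal cubic. Near its singular point the surface is $XY=z^2+u_1z+u_0$. It has a simultaneous resolution over the double cover $z^2+u_1z+u_0=0$ of the strict localization, so this cover dominates $Z'$ locally. The cover has regular, hence irreducible, special fiber, because $\Delta=0$ is smooth at nodal cubics. This proves the claim.

Lift $L'$ to a complement of the radical in the Milnor lattice. By Ebeling's theorem, each element of $O^+(\mathrm{II}_c)$ agrees on $L$ with an element of $\Gamma$. A reflection gives determinant $-1$.

The discrepancy between these two elements is trivial on $L+L^\perp=N^\perp$. It therefore has the form $1+f$ with $f:\Lambda/N^\perp\to N$, and commutes with every isometry fixing $N$ pointwise. So $\Gamma$ contains the image of the commutator subgroup of $O^+(\mathrm{II}_c)$. This subgroup is $SO^+(\mathrm{II}_c)$, since the monodromy group is generated by conjugate reflections. ∎

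## 4. Functions on a Quadratic Module

Put $H=(\mathbb Z/n)^r$. Give $A=H\oplus H^\vee$ its standard symplectic form $\omega$. For a nondegenerate quadratic module $\Lambda$, let
$$V=V(\Lambda)=\{\text{functions }\Lambda\otimes H\to\mathbb C\}.$$
An isometry $\gamma$ has trace $(\#\Lambda^\gamma)^r$ on $V$.

We use the Schrödinger representation of the Heisenberg group. Fix a primitive $n$-th root of unity $\zeta$. For $\lambda=(y,z)\in\Lambda\otimes A$, put
$$(h(\lambda)f)(x)=\zeta^{-\langle x,z\rangle}f(x+y).$$
The commutator of $h(\lambda)$ and $h(\lambda')$ is given by the form $\langle\,,\rangle\otimes\omega$, and $\gamma h(\lambda)\gamma^{-1}=h(\gamma\lambda)$.

A maximal isotropic subgroup $I\subset A$ is given by a subgroup $H'\subset H$ and a symmetric bilinear form $\beta$ on $H'$. Explicitly, $I=\{(u,\chi):u\in H',\ \chi|_{H'}=\beta(u,\cdot)\}$. Hence $\nu=\sum_{H'}\#\operatorname{Sym}^2H'$. Define $Q_{H'}:\Lambda\otimes H'\to\operatorname{Sym}^2H'$ by
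$$Q_{H'}\Bigl(\sum x_i\otimes u_i\Bigr)=\sum Q(x_i)u_i^2+\sum_{i<i'}\langle x_i,x_{i'}\rangle u_iu_{i'}.$$
Let $f_I(x)=\zeta^{\beta(Q_{H'}(x))}$ on $\Lambda\otimes H'$, and let $f_I=0$ elsewhere.

The vector $f_I$ is $O(\Lambda)$-invariant. It is an eigenvector of $h(y,z)$ for $(y,z)\in\Lambda\otimes I$, with eigenvalue $f_I(y)$. Dividing by these eigenvalues gives an action of the group $\Lambda\otimes I$ on $V$ which fixes $f_I$. The vectors $h(\lambda)f_I$, with $\lambda$ running modulo $\Lambda\otimes I$, form an eigenbasis with distinct characters.

For a direct summand $M\subset\Lambda$, let $V^{M,I}$ be the space fixed by $M\otimes I$. It follows that
$$V^{M,I}\text{ has basis }h(\lambda)f_I,\quad\text{with }\lambda\in M^\perp\otimes A\text{ taken modulo }M^\perp\otimes I.\tag{4.1}$$

**Lemma 4.1.**

1. *If $M$ contains $U^r/n$, the subspaces $V^{M,I}$ are linearly independent.*
2. *If $2c-2>r$, the $f_I$ span the $SO^+(\mathrm{II}_c)$-invariants in $V(\mathrm{II}_c/n)$.*

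*Proof.* For $x\in\Lambda\otimes H$, let $H_x$ be the smallest subgroup with $x\in\Lambda\otimes H_x$. When $\Lambda=U^r/n$, the pair $(H_x,Q_{H_x}(x))$ takes every possible value. Given a relation among the $f_I$, choose a maximal $H'$ occurring in it and restrict to those $x$ with $H_x=H'$. Independence of characters gives a contradiction. Now (1) follows, since $V^{M,I}\subset f_I\otimes V((U^r)^\perp)$.

For (2), it suffices to show that this pair determines the orbit of $x$, since the pair takes $\nu$ values. Write $H_x=\bigoplus\langle u_i\rangle$, with orders $n_{i+1}\mid n_i$. Then $x=\sum x_i\otimes u_i$, where the $x_i$ may be lifted to a basis of a primitive sublattice of $\mathrm{II}_c$.

Primitive embeddings of a lattice of rank at most $r$ into an even unimodular lattice containing $U^{r+1}$ are unique up to isometry [BHPV, I.2.9]. With $e_i,e_i'$ the standard basis of $U^r$, we may therefore assume
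$$x_i=e_i+Q(x_i)e_i'+\sum_{i'<i}\langle x_i,x_{i'}\rangle e'_{i'}.$$
Using the spare copy of $U$, the isometry can be taken in $SO^+$. The resulting $x$ depends only on the coefficients in $x_i$ modulo $n_i$, that is, on $Q_{H_x}(x)$. ∎

**Construction 4.2.** Put $c_0=r+2$. Let $L\subset\Lambda$ be the lattice of a bubble of height $c_0$, with radical $N$. The operators $h(N\otimes A)$ form a group action which preserves each $V^{L,I}$.

For $\eta\in I$, let $V_{L,I,\eta}\subset V^{L,I}$ be the sum of the eigenspaces with characters
$$e\otimes u\mapsto\zeta^{\phi(e)\,\omega(u,\eta)},\qquad \phi:N\to\mathbb Z/n\text{ surjective}.$$
Define $\pi_{I,\eta}:V\to V_{L,I,\eta}$ in three steps. First project orthogonally to $\bigoplus_{I'}V^{L,I'}$. Then project to the summand indexed by $I$, and finally to these eigenspaces.

The map $\pi_{I,\eta}$ commutes with isometries preserving $L$. By the double commutant theorem, it lies in the algebra generated by $h(L\otimes A)$.

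**Lemma 4.3.** *Suppose $L\subset L'\subset\Lambda$, where $L'\cong\mathrm{II}_c/n$. Choose $\eta_I\in I$ for every $I$. Then $\bigoplus_I\pi_{I,\eta_I}$ is injective on the $SO^+(\mathrm{II}_c)$-invariants of $V$.*

*Proof.* Write $V=V(L')\otimes V(L'^\perp)$. By Lemma 4.1, an invariant vector has the form $\sum f_I\otimes v_I$. Its image under $\pi_{I,\eta_I}$ is $f_I'\otimes v_I$, where $f_I'$ is the projection of $f_I$ to the chosen eigenspaces. We need $f'_I\ne0$.

The characters of $N\otimes A$ occurring in $f_I$ are trivial on $N\otimes I$, so they lie in $\operatorname{Hom}(N,I)$. The group $L'\otimes I$ fixes $f_I$ and translates these characters through the surjection $L'\otimes I\to\operatorname{Hom}(N,I)$. So all of them occur. ∎

## 5. A Lefschetz Theorem for Bubbling

**Setup 5.1.** Fix $\mathscr L$, $\varphi$, and some bubbles together with their positions. Let $Y$ be the variety of good equations with these data. It is open in the space of $w\in W(\mathscr L')$ having a prescribed restriction $\xi'$ to $D'$. Here $\mathscr L'$ is the line bundle on the component $B$, and $D'$ is $D$ together with the nodes.

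Fix $m$ further points $t_1,\dots,t_m$. Let $\mathcal Y\to\mathbb A^m$ be the family of Construction 3.5 for these points, all with height $c$. Let $\mathscr A$ be a nontrivial Artin–Schreier sheaf pulled back along $\sigma_1+\dots+\sigma_m$.

**Proposition 5.2.** *Let $F$ be a local system on $\mathcal Y$ whose monodromy factors through that of $\Lambda$. Then $H^j(\mathcal Y,F\otimes\mathscr A)=0$ for $j<2m$.*

The sheaf $\mathscr A$ has no cohomology on $\mathbb A^1$. So this statement compares $Y$ with its degenerations.

*Proof.* **Step 1: reduction to stalks.** Let
$$\mathcal C=\{(s,w):a_i|_{D'}=s^i\xi'_i\}.$$
This is an affine space on which $\mathbb G_m$ acts with positive weights. Rescaling equations gives a map $\mathbb G_m\times\mathcal Y\to\mathcal C$. Let $\mathscr P$ be the derived direct image of $F\otimes\mathscr A$. It suffices to prove that $H^j(\mathcal C\setminus0,\mathscr P)=0$ for $j<2m$.

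Let $\mathcal C_0\subset\mathcal C$ be cut out by the $16cm$ equations $a_{i\mu}=0$, for $\mu<ic$, at the points $t_k$. The fibers of our map have dimension $O(cm)$. Hence $\mathscr P|_{\mathcal C_0}$ lies in ${}^pD^{\ge\dim\mathcal C-Ccm}$, and $H^j_c(\mathcal C\setminus\mathcal C_0,\mathscr P)=0$ for $j<\dim\mathcal C-Ccm$.

For an equivariant complex with zero stalk at the origin, the contraction principle gives $R\Gamma(\mathcal C\setminus0,-)=R\Gamma_c(\mathcal C,-)[1]$. Apply this to the extension by zero from $\mathcal C\setminus\mathcal C_0$. By (3.1), we may replace $\mathcal C\setminus0$ by $\mathcal C_0\setminus0$ in degrees below $2m$.

Put $e=\lfloor d/20\rfloor$, and let $\Sigma\subset\mathcal C$ be the preimage of $\Sigma_e$. Lemma 3.1 gives it codimension at least $e/4-5\deg D'$. So removing $\Sigma$ also changes nothing in these degrees. We are reduced to showing that the stalk of $\mathscr P$ at a closed point $x\in\mathcal C_0\setminus\Sigma$ lies in degrees at least $2m$.

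**Step 2: a product decomposition near $x$.** Let $S_0\subset B$ consist of the points of $D'$ and the multiple zeros of $\Delta$ other than the $t_k$. Over the strict localization $\mathcal C_{(x)}$, let $Z_0$ be the part of $\operatorname{div}\Delta$ specializing into $S_0$. Let $Z_k$ be the part specializing to $t_k$. Put
$$Z_0^+=2Z_0+D'+S_0,\qquad Z_k^+=2Z_k+6c\,t_k .$$
Let $T_k$ parameterize a divisor $Z_k$ together with an equation on $Z_k^+$ whose discriminant vanishes on $Z_k$. For $T_0$, include also $s$ and the condition on $D'$.

The space of tuples $(s,w,Z_0,\dots,Z_m)$ is étale over $\mathcal C$ at $x$, by Hensel's lemma. Near this point it is also an affine bundle over $\prod T_k$, because $\sum\deg Z_k^+\le\deg\mathscr L'-2g$. Thus $\mathcal C_{(x)}$ is a strict localization of the product of the $T_k$ with an affine space, and each $T_k$ is smooth at the relevant point.

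The substitution (3.2) at $t_k$ involves only the factor $T_k$, and goodness is a separate condition on each factor. Hence $\mathbb G_m\times\mathcal Y$ is locally a product of spaces $\widetilde T_k\to T_k$ and the affine space.

We claim that $F$ is a sum of external products. The Weierstrass surfaces have isolated singularities. So their vanishing cycles over $\mathcal C_{(x)}$ are constructible and commute with base change ([Org, Prop. 6.1], [Sai]).

Choose a section of $\mathcal C_{(x)}$ over the strict localization of $T_k$. Pulling back along the resulting retraction changes $w$ only by a multiple of $Z_k^+$. By Lemma 3.2, the vanishing cycles at the singular points belonging to $Z_k$ are therefore pulled back from $T_k$.

After passing to a product of covers, all the vanishing cycles become generically constant. The exact sequence of vanishing cycles shows that the remaining monodromy is unipotent on $H^2$ of the Weierstrass surface. It is then unipotent on the summand $H^1(B,G)$. By Lemma 3.6(2) it is unipotent on $\Lambda$, since $R$ and the lattices of the fixed bubbles are constant. So the remaining monodromy group is nilpotent of order prime to $p$.

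Lemma A.1 now writes $F$ generically as a sum of external products $\boxtimes F_k$. Since $F$ is lisse, each $F_k$ extends to a local system on $\widetilde T_k$.

**Step 3: one factor.** By the Künneth formula, it remains to prove that $H^0$ and $H^1$ of $F_k\otimes\mathscr A$ vanish on $\widetilde T_k$ for $k\ge1$. Here $T_k$ is strictly localized.

The part $\sigma_k\ne0$ is $T_k^\circ\times\mathbb G_m$, with $T_k^\circ$ a nonempty open subset of $T_k$. On this part $H^0=0$ and $H^1=H^0(T_k^\circ,F_k)$. The residue map along $\sigma_k=0$ extends a section of $F_k$ to $\widetilde T_k$ and restricts it to that divisor.

Since $T_k^\circ$ is connected, a nonzero section vanishes nowhere, and neither does its extension. The divisor is nonempty, because $x\in\mathcal C_0$ and good bubbles exist over the generic point of $\mathcal C_0$. So the residue map is injective. The Gysin sequence finishes the proof. ∎

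Wild ramification causes no trouble here, because it is confined to the individual factors $T_k$.

## 6. The Vanishing Theorem

Fix a rank one local system $\theta$ of finite order on $\operatorname{Pic}^d_B$. For each maximal isotropic $I\subset A$, fix generators $\eta_{I,1},\dots,\eta_{I,2r}$. Put $c=2c_0$.

**Definition 6.1.** A *marked family* $X$ is a variety of good equations, with $(\mathscr L,\varphi)$ varying, whose bubbles are of two kinds.

- A *frozen bubble* has height $c$ and a fixed position. It equals a specified bubble under a trivialization of $\mathscr L$ at that point, and this trivialization is part of the data.
- A *probe* is an arbitrary good bubble of height $c_0$. Its position ranges over a specified dense open subset of $B$, avoiding $D$ and the other bubbles. It carries a label $(I,\eta)$, with $\eta$ one of the generators of $I$.

With $M$ as in Lemma 3.6, define local systems on $X$ by
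$$\mathcal V=\theta\otimes\bigcap_{\text{probes }k}V_{L_k,I_k,\eta_k},\qquad\mathcal T=\sum_I\mathcal V^{M,I},\qquad\mathcal E=\mathcal V/\mathcal T .$$

The operators $h(M\otimes A)$ preserve $\mathcal V$, because $M$ is orthogonal to each $L_k$. Adding one more bubble shows that $M$ contains $U^r/n$. So the sum defining $\mathcal T$ is direct, by Lemma 4.1. The variety $X_0$ is the marked family with no bubbles.

### 6.1. Moving the Probes

**Lemma 6.2.** *Suppose that, for some $I$, each label $(I,\eta_{I,i})$ is carried by at least $2j+1$ probes. Then $H^{\le j}(X,\mathcal E)=0$.*

*Proof.* Let $J$ be the set of probes whose label begins with $I$. By the fiber principle, we may work on a fiber of the map deleting these probes. There the elliptic curve $E$ over $B$ is fixed.

The fiber is the complement of the diagonals $t_k=t_{k'}$ in a product with one factor for each probe. Each factor is smooth, with irreducible fibers, over an open subset of $B$. Pull it back to the connected cover trivializing $E[n]$, and call the result $Z_k$. It suffices to prove the vanishing on this finite cover.

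Let $V'=\bigcap_{k\in J}V_{L_k,I,\eta_k}$. Then $\mathcal E$ is a subquotient of $\theta\otimes V'/(V'\cap V^{M,I})$. By (4.1), $V'$ is spanned by the vectors
$$h(\lambda)f_{I,\phi},\qquad\lambda\in\Bigl(\bigoplus_JL_k\Bigr)^{\!\perp}\otimes A .$$
Here $\phi=(\phi_k)$ is a tuple of surjections $N_k\to\mathbb Z/n$, and $f_{I,\phi}$ is the corresponding eigencomponent of $f_I$.

Monodromy fixes $f_{I,\phi}$. By Lemma 3.6(3), it changes $\lambda$ by adding, for each $k$, the holonomy of the torsor $\lambda$ along the path of $t_k$. This holonomy lies in $N_k\otimes A$, which acts on $f_{I,\phi}$ by a character. So each nonzero vector above spans a rank one local system $\boxtimes\chi_k$. The factor $\chi_k$ is attached to the $\mathbb Z/n$-torsor $\phi_k(x_k)$, where $x_k=\omega(\lambda,\eta_k)\in\Lambda$.

Suppose the vector is not in $V^{M,I}$. Then $\omega(\lambda,\eta)\notin M^\perp$ for one of the generators $\eta$. By Lemmas 3.6(2) and 3.3(2), $\chi_k$ is nontrivial for the $2j+1$ or more probes with that label.

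Twisting by $\theta$ multiplies $\chi_k$ by a character of $\pi_1(B)$. This cannot make $\chi_k$ trivial, because $\phi_k|_{E[n']}$ is not invariant under $\operatorname{SL}_2(\mathbb Z/n)$.

Now use the Leray sequence for the inclusion into $\prod Z_k$, as in [Tot]. Its term $E_2^{b,a}$ is a sum of groups $H^b(Z,\boxtimes\chi_k)$, where $Z$ is an intersection of diagonals of codimension $a$. At least $2j+1-2a$ of the $Z_k$ with nontrivial $\chi_k$ are direct factors of $Z$. A nonzero term thus has $2a+b\ge2j+1$, and so $a+b>j$. ∎

### 6.2. Producing Probes

**Proposition 6.3.** *Let $X$ be a marked family with $H^j(X,\mathcal E)\ne0$. Let $t_1,\dots,t_m$, with $m\ge j+2$, be points avoided by $D$ and by all bubbles of $X$. Choose a generator $\eta_I$ for each $I$. Then one of the following holds.*

1. *Adding $s\ge1$ frozen bubbles at some of the $t_k$ gives a marked family with $H^{j'}(\mathcal E)\ne0$ for some $j'\le j-s/2$.*
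2. *There are $k$ and $I$ such that adding a probe labeled $(I,\eta_I)$, with any range containing $t_k$, gives a marked family with $H^j(\mathcal E)\ne0$.*

*Proof.* **Step 1: detection on degenerations.** Let $\mathcal X\to\mathbb A^m$ be the family of Construction 3.5 over $X$, with height $c$ at each $t_k$. The sheaves $\mathcal V$ and $M$ extend to $\mathcal X$. For $J\subset\{1,\dots,m\}$, the stratum on which exactly the $\sigma_k$ with $k\in J$ vanish is $X_J\times\mathbb G_m^{m-|J|}$. Here $\dim X_J=\dim X$. On $X_J$, put
$$M_J=M\cap\Bigl(\bigoplus_JL_k\Bigr)^{\!\perp},\qquad\mathcal T_J=\bigoplus_I\mathcal V^{M_J,I},\qquad\mathcal E_J=\mathcal V/\mathcal T_J.$$

By Lemma 3.6(1), $M/M_J=\bigoplus_JL_k^\vee$. So $\mathcal V^{M_J,I}$ decomposes under characters of $\bigoplus_JL_k^\vee\otimes I$. Let $\mathcal V_{I,J}$ be the part on which the character is nontrivial on every summand. It is a local system on the closed set $\sigma_J=0$, and
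$$\mathcal T_J=\bigoplus_I\bigoplus_{J'\subset J}\mathcal V_{I,J'}.$$
We obtain an exact sequence of constructible sheaves on $\mathcal X$,
$$0\to\mathscr G\to\mathcal V^\vee\to\bigoplus_{I,J}\mathcal V_{I,J}^\vee\to0,$$
where $\mathscr G$ restricts to $\mathcal E_J^\vee$ on the stratum indexed by $J$.

Apply Proposition 5.2 to $\mathcal V$. Apply it also to each $\mathcal V_{I,J}$, using the $m-|J|$ remaining points. By the fiber principle and duality, the last two terms of the sequence, twisted by $\mathscr A^\vee$, have no compactly supported cohomology above degree $2\dim X$. Since $m\ge j+2$,
$$H_c^{2\dim X-j+m}(\mathcal X,\mathscr G\otimes\mathscr A^\vee)=0.\tag{6.1}$$

Suppose $H^{j+1-|J|}(X_J,\mathcal E_J)\ne0$ for some $|J|\ge2$. Fixing the new bubbles and using the fiber principle gives (1). So assume these groups vanish.

On $\mathbb G_m$, the cohomology of $\mathscr A$ is one-dimensional and lies in degree $1$. Its generator has nonzero residue at $0$. Stratifying $\mathcal X$ in (6.1) and dualizing therefore shows that
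$$(\operatorname{sp}_{\sigma_k})_k:H^j(X,\mathcal E)\longrightarrow\bigoplus_kH^j(X_{\{k\}},\mathcal E_{\{k\}})$$
is injective. Choose $\alpha\in H^j(X,\mathcal V)$ and $k$ such that $\operatorname{sp}_{\sigma_k}\alpha$ has nonzero image $\alpha_k$ in $H^j(X_{\{k\}},\mathcal E_{\{k\}})$.

If fixing the $k$-th bubble ever gives nonzero cohomology below degree $j$, we are again in case (1). Otherwise the fiber principle shows that $\alpha_k$ stays nonzero when we fix a general bubble $b$. Let $\epsilon$ be its value at $\infty$. The locus with this cubic at the node is a product $X'\times\mathfrak B$, with $\mathfrak B$ as in §3.3.

**Step 2: a bubble on the bubble.** At $t_k$, consider the two-parameter family of good equations
$$a_{i\mu}=\sigma^{\,n(ic-\mu)}\;\tau^{\,n\max(0,\;ic_0-\mu)}\;\beta_{i\mu}.$$
Where $\tau\ne0$, the parameter $\sigma$ produces our bubble of height $c$, with lattice $L$ and radical $N$. Where $\sigma\ne0$, the parameter $\tau$ produces a bubble of height $c_0$ at $t_k$, with lattice $L_0$. Where both vanish, the small bubble is attached to the large one. By purity, $\Lambda$ extends over the whole family.

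On $\sigma=\tau=0$ we have $L_0\subset L$. Lemma 3.6(1), applied over $\mathbb P^1$, shows that $L_0$ maps isomorphically to a direct summand of $L/N$. So $L_0$ lies in a complement $L'$ to $N$ in $L$.

The operators $\pi_{I,\eta_I}$ attached to $L_0$ preserve $\mathcal V$, its subsheaf $\mathcal T_{\{k\}}$, and the orthogonal complement of that subsheaf. So does $\Gamma$. By Proposition 3.7 and Lemma 4.3,
$$\bigoplus_I\pi_{I,\eta_I}\ \text{ is injective on }\ \mathcal E_{\{k\}}^{\,\Gamma}.\tag{6.2}$$

The locus $\sigma=0$ with cubic $\epsilon$ at the node is $X'\times\widetilde{\mathfrak B}$. Here $\widetilde{\mathfrak B}$ is smooth and connected, and its part $\tau\neq0$ is $\mathfrak B\times\mathbb G_m$. The sheaf $L$ is pulled back from $\widetilde{\mathfrak B}$. By Lemma 3.6(3), $\Lambda/L=(L^\perp)^\vee$ is pulled back from $X'$. By Lemma A.1, the monodromy therefore factors through $\pi_1(X')\times\pi_1(\widetilde{\mathfrak B})$.

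Since $\alpha_k$ is nonzero on $X'\times\{b\}$, its Künneth component in $H^j(X',\mathcal E_{\{k\}}^\Gamma)$ is nonzero. If $b_0\in\widetilde{\mathfrak B}$ has $\tau=0$, this component is the restriction of $\operatorname{sp}_\tau\alpha_k$ to $X'\times\{b_0\}$. The injection (6.2) splits, by semisimplicity. So for some $I$,
$$\pi_{I,\eta_I}\operatorname{sp}_\tau\operatorname{sp}_\sigma\alpha\ne0\quad\text{with coefficients in }\mathcal E_{\{k\}}.\tag{6.3}$$

**Step 3: releasing the small bubble.** Let $X^+$ be $X$ with a new probe labeled $(I,\eta_I)$. Construction 3.5, with the position varying, gives a class $\pi_{I,\eta_I}\operatorname{sp}_\tau\alpha\in H^j(X^+,\mathcal E)$.

Suppose this class is zero. Pull it back to $\{\tau=0,\ \sigma\ne0\}$ and apply $\operatorname{sp}_\sigma$. The sheaf $M$ of $X^+$ specializes to one containing $M_{\{k\}}$, so the sheaf $\mathcal T$ of $X^+$ specializes into $\mathcal T_{\{k\}}$. The two specializations commute up to sign, and this contradicts (6.3). Hence (2) holds. ∎

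**Theorem 6.4.** *If $d\ge C\bigl(g+\deg D+r^2\nu\,(j_0+1)\bigr)$, then $H^j(X_0,\mathcal E)=0$ for $j\le j_0$. If $n$ is an odd prime, the same holds for $\theta\otimes\det\Lambda$, where $\det\Lambda$ is regarded as a character with values $\pm1$.*

*Proof.* Suppose not, and apply Proposition 6.3 repeatedly with $m=j_0+2$. To supply the points $t_k$, choose a large finite set $\Omega\subset B\setminus D$ in advance and use fresh points of $\Omega$ at each step. A probe created at $t_k$ ranges over the complement of $D\cup(\Omega\setminus t_k)$. For each $I$, use its generators in cyclic order.

Steps of the first kind add at most $2j_0$ frozen bubbles in total, since the degree cannot become negative. So we eventually have $2r\nu(2j_0+1)$ probes, which contradicts Lemma 6.2. All the bubbles present at any stage have total height $O(r^2\nu(j_0+1))$. Thus (3.1) holds throughout.

For the determinant, take $\mathcal V=\theta\otimes\det\Lambda$ and $\mathcal T=0$, and use no probes. By Proposition 3.7 there are no $\Gamma$-invariants, so the Künneth component in Step 2 is zero. Only steps of the first kind can occur, and they cannot continue forever. ∎

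## 7. Proof of the Main Results

### 7.1. Curves of a Fixed Type

Let $(D,\xi)$ be a type defined over $\mathbb F_q$, and let $\mathcal E=V/\mathcal T$ on $X_0$. Let $\rho$ be the number of Frobenius orbits of fiber components missing the zero section. It depends only on $\xi$.

**Lemma 7.1.** *Let $E$ correspond to a point of $X_0(\mathbb F_q)$, with Frobenius $\mathrm{Fr}$. Then*
$$\#\operatorname{Sel}_n(E)^r=\nu+n^{-r\rho}\operatorname{tr}(\mathrm{Fr}\mid\mathcal E).$$
*For every prime $\ell\ne p$ we have $\varepsilon(E)=(-1)^{\dim\operatorname{Sel}_\ell(E)}$. If $n$ is an odd prime, then $\varepsilon(E)=(-1)^\rho\det(-\mathrm{Fr}\mid\Lambda)$.*

*Proof.* We use the standard comparison between $E$ and its surface $S/\mathbb F_q$ (see [Ulm]). The Brauer group of $S$ is the Tate–Shafarevich group of $E$. The map $\operatorname{Pic}S\to E(K)$ is onto, with kernel $\operatorname{Pic}B\oplus\mathbb Z^{1+\rho}$. Also $E(K)[n]=0$, by Lemma 3.3. The Kummer sequence gives
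$$\#H^2(S,\mu_n)=\#(\operatorname{Pic}B/n)\cdot n^{1+\rho}\cdot\#\operatorname{Sel}_n(E).$$
The splitting used in Lemma 3.6 gives $H^2(S,\mu_n)=\operatorname{Pic}B/n\oplus\mathbb Z/n\oplus\Lambda^{\mathrm{Fr}}$. Hence
$$\#\Lambda^{\mathrm{Fr}}=n^\rho\,\#\operatorname{Sel}_n(E).\tag{7.1}$$

On $X_0$ we have $M^\perp=R$, and Frobenius permutes the natural basis of $R$. Choose representatives in $A$ for $A/I$. Then (4.1) gives a basis of $V^{M,I}$ which is permuted by Frobenius, with $n^{r\rho}$ fixed elements. So $\operatorname{tr}(\mathrm{Fr}\mid\mathcal T)=\nu n^{r\rho}$, which proves the first formula.

The $L$-function of $E$ is the ratio of the characteristic polynomials of Frobenius on the $\ell$-adic versions of $\Lambda$ and $R$. Its sign is therefore $(-1)^\rho\det(-\mathrm{Fr})$. For an isometry $\gamma$ of an even unimodular $\mathbb Z_\ell$-lattice, $\det(-\gamma)$ is $-1$ raised to the dimension of the fixed space modulo $\ell$. Combine this with (7.1). ∎

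Fix $\mathscr L\in\operatorname{Pic}^d(B)$. Let $X_{\mathscr L}$ be the variety of pairs $(\varphi,w)$ as in Setup 3.4. It is a $\mathbb G_m$-torsor over a fiber of $X_0\to\operatorname{Pic}^d_B$.

**Proposition 7.2.** *Under the hypothesis of Theorem 6.4, let $F=\mathcal E$, or let $F=\det\Lambda$ with $n$ an odd prime. Then*
$$\Bigl|\sum_{x\in X_{\mathscr L}(\mathbb F_q)}\operatorname{tr}(\mathrm{Fr}_x\mid F)\Bigr|\le(Cn^{12r})^{d+g}\;q^{\dim X_{\mathscr L}+g-j_0/2}.$$

*Proof.* First fix $d$ and the type, and let the extension $\mathbb F_{q^f}$ vary. Characters of $\operatorname{Pic}^0_B(\mathbb F_{q^f})$ give local systems $\theta$ through the Lang isogeny. The Betti numbers of $\theta\otimes F$ on $X_0$ are bounded independently of $\theta$, by Corollary B.2.

Theorem 6.4, duality and Deligne's bounds on weights now show that each twisted sum over $X_0(\mathbb F_{q^f})$ is $O(q^{f(\dim X_0-j_0/2)})$. The implied constant is independent of $f$ and $\theta$. Averaging over characters isolates $\mathscr L$. Thus the sum over $X_{\mathscr L}(\mathbb F_{q^f})$ is $O(q^{f(\dim X_{\mathscr L}+g-j_0/2)})$.

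It follows that every Frobenius eigenvalue on $H^*_c(X_{\mathscr L},F)$ which survives cancellation between even and odd degrees has absolute value at most $q^{\dim X_{\mathscr L}+g-j_0/2}$. Proposition B.3 bounds the number of eigenvalues, since $\operatorname{rank}\Lambda=12d+4g-4$. ∎

### 7.2. Summing over Types

*Proof of Theorems B and E.* Let $d$ be large in terms of $K,n,r$. Put $j_0=\lfloor d/(Cr^2\nu)\rfloor$ and $e=\lfloor j_0/100\rfloor$. Fix $\mathscr L$ of degree $d$, and write $W=W(\mathscr L)$.

By [Ach, §3], each $E$ with Hodge bundle $\mathscr L$ has $(q-1)q^{6d+3(1-g)}/\#\operatorname{Aut}(E)$ equations in $W$. The weighted number of curves of height $d$ is $\asymp_Kq^{10d}$. It therefore suffices to prove
$$\sum_{w\text{ minimal}}\bigl(\#\operatorname{Sel}_n(E_w)^r-\nu\bigr)\ll(Cn^{12r})^d\,q^{\dim W-e/4}.\tag{7.2}$$
Indeed, the right side is $O(2^{-d}q^{\dim W})$ under our hypothesis on $q$.

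First consider $w\notin\Sigma_e$. Fix a place $v_0$. Let $D=\sum(2v(\Delta)+1)v$, where the sum runs over $v_0$ and the multiple zeros of $\Delta$. Then $\deg D\le7e+O(1)$, so there are $O(q^{7e})$ possible divisors $D$.

Each minimal $w$ with this $D$ appears in the sets $X_{\mathscr L}(\mathbb F_q)$, as $\xi$ varies, exactly once for each of the $\#\mathscr O_D^\times$ choices of $\varphi$. There are at most $q^{5\deg D}$ choices of $\xi$. Also,
$$\dim X_{\mathscr L}=\dim W-4\deg D,\qquad\#\mathscr O_D^\times\ge(q/2)^{\deg D}.$$
By Lemma 7.1 and Proposition 7.2, these $w$ contribute $O\bigl((Cn^{12r})^dq^{\dim W+7e-j_0/2}\bigr)$. This is within (7.2).

Now consider $w\in\Sigma_e$. The Kummer sequence gives $\#\operatorname{Sel}_n(E_w)\le\#H^2(S,\mu_n)\le n^{12d+O(g+1)}$. It remains to count these $w$.

Fix a geometric point $\infty\in B$. Let $\Sigma'$ be the set of $w$ satisfying $u_1^2\Delta(w)=u_2^2u_3$ for some section $u_3$ and some nonzero $u_1\in H^0(2g\infty)$, $u_2\in H^0((e+g)\infty)$. Riemann–Roch gives $\Sigma_e\subset\Sigma'\subset\Sigma_{e-g}$. The defining equations have bounded degree in $O(d+g)$ variables. By Bézout's theorem, the components of the closure of $\Sigma'$ have total degree at most $C^{d+g}$.

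An affine variety of dimension $a$ and degree $b$ contains at most $bq^a$ rational points. So Lemma 3.1 gives $\#\Sigma_e(\mathbb F_q)\ll C^dq^{\dim W-e/4}$. This proves (7.2).

For Theorem E, use the same argument with $\det\Lambda$, taking $r=1$ and $n\in\{3,5\}$ different from $p$. ∎

*Proof of Corollary C.* Choose a prime $\ell\ne p$ with $\ell\asymp\log q/\log\log q$ to which Theorem B applies with $r=1$. Put $s=\dim\operatorname{Sel}_\ell(E)$. The limiting average of $\ell^s$ is $\ell+1$, so curves with $s\ge2$ have upper density at most $(\ell+1)/\ell^2$.

By Theorem E and Lemma 7.1, $s$ is odd for a set of density $\frac12$. The bound on the average rank follows from
$$\operatorname{rank}E(K)\le s\le\mathbf 1_{s\text{ odd}}+2\ell^{s-2}.$$
Curves with $s=0$ have lower density at least $\frac12-(\ell+1)/\ell^2$. They have rank $0$, and the $\ell$-primary part of their Tate–Shafarevich group is trivial. Finiteness of one primary part implies the Birch and Swinnerton-Dyer conjecture over function fields [KT]. ∎

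*Proof of Corollary D.* Take any limit of the distributions of $s$, along fields with $q\to\infty$ and heights growing sufficiently fast. By Theorems B and E, its generating function $\Phi(z)$ satisfies $\Phi(\ell^r)=\nu(\ell,r)$ for all $r\ge0$, and $\Phi(-1)=0$. The Poonen–Rains generating function
$$\Phi_0(z)=\prod_{i\ge0}\frac{1+z\ell^{-i}}{1+\ell^{-i}}$$
has the same values. We show that $\Phi=\Phi_0$, in the spirit of Heath-Brown [HB].

The quotient $(\Phi(z)-\Phi_0(z))/\Phi_0(-z)$ is entire. On $|z|=\ell^{r+1/2}$, the Cauchy–Schwarz inequality bounds its numerator by
$$2\sqrt{\Phi_0(\ell^r)\Phi_0(\ell^{r+1})}\ll_\ell|\Phi_0(-z)|.$$
So the quotient is constant. It vanishes at $z=-1$. ∎

## Appendix A. Covers of Products

Let $T_k$ be normal varieties with dense open subsets $T_k^\circ$, and let $T^\circ=\prod T_k^\circ$. We also allow the local variant, in which each $T_k$ and their product are strictly localized at closed points.

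**Lemma A.1.** *Let $T'\to T^\circ$ be a finite étale Galois cover. Suppose its monodromy group becomes solvable of order prime to $p$ on a product of finite étale covers of the $T_k^\circ$. Then $T'$ is dominated by a product of Galois covers. In particular, every local system trivialized by $T'$ is a sum of external products.*

*Proof.* Replace each $T_k$ by its normalization in the given connected cover. For a prime $\ell\neq p$, the Künneth formula shows that $T^\circ$ is connected and that
$$H^1(T^\circ,\mathbb Z/\ell)=\bigoplus_kH^1(T_k^\circ,\mathbb Z/\ell).$$
In the local case this is the Künneth formula for direct images [SGA4½, Th. finitude]. So a cyclic quotient of prime order of the monodromy group is killed by a further product of covers. Induct on the order of the group, and take Galois closures at the end. ∎

## Appendix B. Betti Numbers

Following Katz [Kat], we bound Betti numbers through Euler characteristics of linear sections. For a perverse sheaf $\mathscr P$ on projective space, let $\chi_i$ be the Euler characteristic of its restriction to a general linear subspace of codimension $i$. Put
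$$\delta_i(\mathscr P)=(-1)^i(\chi_i-2\chi_{i+1}+\chi_{i+2}).$$

**Lemma B.1.** *The numbers $\delta_i$ are nonnegative and additive in exact sequences, and $\dim H^*(\mathscr P)\le\sum_i(i+1)\delta_i(\mathscr P)$.*

*Proof.* Remove one general hyperplane and take cohomology relative to a second. By Beilinson's lemma [Bei, 3.3], the result is concentrated in degree $0$. Its dimension is therefore $\delta_0$. The same applies to each linear section. Now use the relative and Gysin exact sequences. ∎

**Corollary B.2.** *Let $\mathscr P$ be a constructible complex on a projective variety. Then $\dim H^*(\mathscr P\otimes\theta)$ is bounded as $\theta$ runs over rank one local systems of finite order.*

*Proof.* Pass to the perverse cohomology sheaves. By Deligne's theorem [Ill1], locally isomorphic complexes on a proper variety have equal Euler characteristics. So the $\chi_i$ do not depend on $\theta$. ∎

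**Proposition B.3.** *For $F=V$ or $F=\det\Lambda$, we have $\dim H^*_c(X_{\mathscr L},F)\le C^{d+g}\operatorname{rank}F$.*

*Proof.* Lift $B$, $\mathscr L$, and a local coordinate $t$ at each point of $D$ to the Witt ring $\mathcal O$. Lift $\xi$ at each such point to an equation $\tilde\xi$ over $\mathcal O[t]$ whose discriminant is squarefree in characteristic zero. The local divisors of $t\Delta(\tilde\xi)^2$ give a lift $\widetilde D$ of $D$.

Let $\widetilde X$ parameterize a generator $s$ of $\mathscr L|_{\widetilde D}$ and an equation with $a_i|_{\widetilde D}=\tilde\xi_is^i$. We require the section $\Delta_1$, obtained from $\Delta$ by removing its fixed zeros in $\widetilde D$, to have only simple zeros. Then $\widetilde X$ is the complement of a hypersurface in a projective space over $\mathcal O$, of dimension $a=O(d)$. Its special fiber is $X_{\mathscr L}$.

By Lemma 3.2, near their singular points our surfaces are isomorphic to the fixed ones given by $\tilde\xi$. These have rational double points. They therefore admit a simultaneous resolution after a finite extension of $\mathcal O$ [Art]. Hence $F$ extends to a local system on $\widetilde X$.

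Let $\mathscr P$ be the extension by zero of $F[a]$ on the special fiber. Let $\mathscr P'$ be the nearby cycles of the corresponding sheaf on the generic fiber. By theorems of Gabber [Ill2], extension by zero from an affine open subscheme over a trait preserves perversity, and so do the suitably shifted nearby and vanishing cycles. Thus $\mathscr P$ is a perverse subsheaf of $\mathscr P'$, and $\delta_i(\mathscr P)\le\delta_i(\mathscr P')$.

Nearby cycles commute with passage to a generic linear section, by smooth base change. In characteristic zero, the Euler characteristic of a local system is its rank times that of the variety. So $|\chi_i(\mathscr P')|=\operatorname{rank}F\cdot|\chi(Z_i)|$, where $Z_i$ is a general linear section of $\widetilde X_{\mathbb C}$.

It remains to bound $\chi(Z_i)$. Fix two sections without common zeros of a line bundle of degree $C(d+g)$. The first jet of $\Delta_1$ vanishes nowhere exactly when both sections can be obtained by pairing this jet with a global section of the twisted dual jet bundle. In that case the choices form an affine space of constant dimension.

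Adjoin these choices, and the inverse of $s$, as variables. We get an affine bundle over $Z_i$ which is a closed subvariety of $\mathbb C^{O(d+g)}$, defined by equations of bounded degree. Milnor's bound [Mil], which does not depend on the number of equations, gives $|\chi(Z_i)|\le C^{d+g}$. Now apply Lemma B.1. ∎

## References

[Ach] N. Achenjang, *The average size of 2-Selmer groups of elliptic curves in characteristic 2*, arXiv:2310.08493.

[Art] M. Artin, *Algebraic construction of Brieskorn's resolutions*, J. Algebra 29 (1974).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[Bei] A. Beilinson, *On the derived category of perverse sheaves*, Lecture Notes in Math. 1289 (1987).

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact complex surfaces*, 2nd ed., Springer, 2004.

[BKLPR] M. Bhargava, D. Kane, H. Lenstra, B. Poonen, E. Rains, *Modeling the distribution of ranks, Selmer groups, and Shafarevich–Tate groups of elliptic curves*, arXiv:1304.3971.

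[BS] M. Bhargava, A. Shankar, *The average size of the 5-Selmer group of elliptic curves is 6, and the average rank is less than 1*, arXiv:1312.7859, and their papers on $n=2,3,4$ cited there.

[BSW] M. Bhargava, A. Shankar, X. Wang, *Geometry-of-numbers methods over global fields II: Coregular representations*, arXiv:2604.16978.

[dJ] A. J. de Jong, *Counting elliptic surfaces over finite fields*, Mosc. Math. J. 2 (2002).

[Eb] W. Ebeling, *An arithmetic characterisation of the symmetric monodromy groups of singularities*, Invent. Math. 77 (1984).

[EL] J. Ellenberg, A. Landesman, *Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields*, arXiv:2310.16286.

[EVW] J. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).

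[FLR] T. Feng, A. Landesman, E. Rains, *The geometric distribution of Selmer groups of elliptic curves over function fields*, arXiv:2003.07517.

[HB] D. R. Heath-Brown, *The size of Selmer groups for the congruent number problem, II*, Invent. Math. 118 (1994).

[HLN] Q. P. Hồ, V. B. Lê Hùng, B. C. Ngô, *Average size of 2-Selmer groups of elliptic curves over function fields*, arXiv:1310.7963.

[Ill1] L. Illusie, *Théorie de Brauer et caractéristique d'Euler–Poincaré (d'après P. Deligne)*, Astérisque 82–83 (1981).

[Ill2] L. Illusie, *Perversité et variation*, Manuscripta Math. 112 (2003).

[Kat] N. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).

[KT] K. Kato, F. Trihan, *On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$*, Invent. Math. 153 (2003).

[Lan] A. Landesman, *The geometric average size of Selmer groups over function fields*, arXiv:1811.00966.

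[LL] A. Landesman, I. Levy, *The stable homology of Hurwitz modules and applications*, arXiv:2510.02068.

[Mil] J. Milnor, *On the Betti numbers of real varieties*, Proc. Amer. Math. Soc. 15 (1964).

[Org] F. Orgogozo, *Modifications et cycles proches sur une base générale*, Int. Math. Res. Not. (2006).

[PR] B. Poonen, E. Rains, *Random maximal isotropic subspaces and Selmer groups*, arXiv:1009.0287.

[Sai] T. Saito, *The characteristic cycle and the singular support of a constructible sheaf*, arXiv:1510.03018, §1.2.

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*.

[SGA4½] P. Deligne, *Cohomologie étale*, Lecture Notes in Math. 569 (1977).

[Tot] B. Totaro, *Configuration spaces of algebraic varieties*, Topology 35 (1996).

[Ulm] D. Ulmer, *Elliptic curves over function fields*, IAS/Park City Math. Ser. 18 (2011).
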